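\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introA}{Theorem \ref{thm:main}}
\newtheorem*{introB}{Theorem \ref{thm:matroids}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\an}{{\mathrm{an}}}
\newcommand{\et}{{\text{\'et}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}

\title{Universality of Skeletons}
\author{Claude}
\date{Autonomous unpublished manuscript}
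\subjclass[2020]{14G22, 14T20, 05B35}

\begin{document}

\begin{abstract}
We investigate which homotopy types occur as skeletons of smooth projective varieties over a complete, non-trivially valued non-Archimedean field $K$. To every scheme $S$ of finite type over $\Z$ we attach a finite three-dimensional complex, independent of $K$, which occurs over $K$ if and only if $S$ has a $K$-point. It follows that the homotopy types of skeletons over $K$ determine the characteristic of $K$, and that they determine a local field up to isomorphism. The complexes are built from matroids. We realize them by covers branched near hyperplane arrangements, and we recover an algebraic representation of the matroid from any other realization.
\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be a complete non-Archimedean field whose absolute value is not trivial, and let $X$ be a smooth projective variety over $K$. If $X$ has a strictly semistable model, then Berkovich \cite{Ber99} showed that $X^\an$ retracts onto a skeleton, the dual complex of the special fiber. Hrushovski and Loeser \cite{HL} constructed a deformation retraction onto a finite complex without assuming that such a model exists. Gubler, Rabinoff and Werner \cite{GRW} proved that for a sch\"on subvariety of a torus, a skeleton can be read off from the tropicalization and the initial degenerations. This is their tropical skeleton, which they identify with the parameterizing complex of Helm and Katz \cite{HK}.

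It is natural to ask which spaces arise in this way. We call a topological space \emph{skeletal over $K$} if it is homotopy equivalent to $X^\an$ for some smooth projective variety $X$ over $K$. Every finite connected graph is skeletal; see the survey \cite{Pay}. In higher dimension, Helm and Katz \cite{HK} found restrictions on the skeleton of a variety in terms of its cohomology. Cartwright \cite{Car} proved that a surface of negative Euler characteristic is not the dual complex of a semistable degeneration of algebraic surfaces. By contrast, every finite simplicial complex is the dual complex of some normal crossings divisor \cite{Kol14}. None of these results distinguishes one ground field from another.

We show that the answer does depend on the field, and that it encodes the solvability in $K$ of arbitrary Diophantine equations.

\begin{introA}
Let $S$ be a scheme of finite type over $\Z$. There is a finite complex $\Delta$ of dimension three such that, for every complete non-trivially valued non-Archimedean field $K$, the following are equivalent:
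\begin{enumerate}
\item $S(K)\neq\emptyset$.
\item $\Delta$ is homotopy equivalent to $X^\an$ for a smooth projective threefold $X$ over $K$.
\item $\Delta$ is skeletal over $K$.
\item There are a smooth projective variety $X$ over $K$ and a continuous map $X^\an\to\Delta$ which is injective on rational cohomology.
\end{enumerate}
\end{introA}

For instance, there are complexes which are skeletal over $\C_p$ but over no field of characteristic $p$, and conversely. Two non-Archimedean local fields have the same skeletal spaces only if they are isomorphic (Corollary~\ref{cor:local}).

Theorem~\ref{thm:main} is a universality theorem in the tradition of Mn\"ev \cite{Mne} and Vakil \cite{Vak}. Its closest predecessor is the theorem of Katz and Payne \cite{KP} that the realization spaces of tropical fans are universal. They prescribe a weighted fan in the cocharacter space of a torus, and this forces a realization to be a linear subspace. Here only a homotopy type is prescribed. No coordinates, integral affine structure or model are given, and the dimension of $X$ is arbitrary.

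Our complexes are easy to describe. Let $\Theta$ be the graph with two vertices joined by three edges. Let $\Sigma$ be a simplicial complex with finite vertex set $E$. We consider the polyhedral product
\begin{equation}\label{eq:Delta}
\Delta_\Sigma=\big\{\theta\in\Theta^E \ \big|\ \{i\in E\mid \theta_i\text{ is not a vertex}\}\in\Sigma\big\}.
\end{equation}

\begin{introB}
If $\Sigma$ is the independence complex of a matroid which is linear over $K$, then $\Delta_\Sigma$ is skeletal over $K$. If $\Delta_\Sigma$ is skeletal over $K$, then $\Sigma$ is the independence complex of a matroid which is algebraic over $\bar K$. In particular, if $K$ is algebraically closed of characteristic zero, then $\Delta_\Sigma$ is skeletal over $K$ if and only if $\Sigma$ is the independence complex of a matroid which is linear over $\C$.
\end{introB}

The paper is organized as follows. In \S\ref{sec:top} we collect facts on the topology of Berkovich spaces. In \S\ref{sec:arr} we realize $\Delta_\Sigma$ for a linear matroid by a fiber product of double covers. Abelian covers branched along arrangements also appear in \cite{Vak}. The feature needed here is that the homotopy type of our cover depends neither on the arrangement representing the matroid nor on the field.

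In \S\ref{sec:fib} we go in the other direction. We show that a map $X^\an\to\Theta$ which is injective on cohomology determines a fibration of $X_{\bar K}$ over a curve. This is an analogue of the fibration theorems of Siu and Beauville for complex varieties; see \cite{Bea}. We deduce it from generic vanishing, following Green--Lazarsfeld \cite{GL}, Hacon \cite{Hac} and Hacon--Patakfalvi \cite{HP}. Cup products then tell us which of these fibrations are algebraically independent. Maps to curves were used for a related purpose by van Dobben de Bruyn \cite{vDdB}, in his work on lifting to characteristic zero.

In \S\ref{sec:eq} we pass from algebraic matroids to equations. The method is von Staudt's, in the form developed for algebraic matroids by Evans and Hrushovski \cite{EH}; see also \cite{CV,BY}. It produces a solution in a division ring attached to an algebraic group over $\bar K$, and we add a descent argument which yields a solution in $K$ itself. The main theorem and its consequences are proved in \S\ref{sec:univ}.

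\section{The topology of analytifications}\label{sec:top}

\subsection{General notation}
A \emph{non-Archimedean field} is always complete and non-trivially valued, and $K$ denotes such a field. A \emph{variety} is a geometrically integral separated scheme of finite type over a field. For a scheme $Z$ over the algebraic closure $\bar K$, we write $Z^\an$ for its analytification over the completion of $\bar K$. Every vertex of a simplicial complex is a face, so our matroids have no loops. The main notations are listed in Appendix~A.

\subsection{Finiteness and extension of scalars}\label{par:finite}
Let $Y$ be a quasi-projective $K$-scheme. Then $Y^\an$ is paracompact and has covering dimension at most $\dim Y$, and it is connected if and only if $Y$ is \cite[\S\S3.2, 3.4]{Ber90}. It is locally contractible and has the homotopy type of a finite complex \cite[Theorems~14.2.1 and 14.4.1]{HL}. Thus its singular, sheaf and \v Cech cohomology groups agree, are finitely generated, and vanish above degree $\dim Y$.

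\begin{lem}\label{lem:transfer}
If $Y$ is projective, then $H^*(Y^\an,\Q)\to H^*(Y_{\bar K}^\an,\Q)$ is injective.
\end{lem}

\begin{proof}
The space $Y_{\bar K}^\an$ is the inverse limit of the compact spaces $Y_{K'}^\an$ for $K'/K$ finite and normal. Each of these has $Y^\an$ as its quotient by the finite group $\Aut(K'/K)$, so pull-back to $Y_{K'}^\an$ is injective on rational cohomology. We conclude by continuity of \v Cech cohomology.
\end{proof}

\subsection{Comparison with the \'etale topology}\label{par:etale}
Let $Y$ be projective over $K$. A finite topological covering of $Y^\an$ is a finite \'etale analytic covering, so by GAGA it comes from a finite \'etale covering of $Y$. For a projective variety $Z$ over $\bar K$, the \'etale fundamental group does not change on completing $\bar K$. Hence $\pi_1^\et(Z)$ surjects onto the profinite completion of $\pi_1(Z^\an)$.

We fix a prime $\ell$ which is invertible in the residue field of $K$. The comparison theorem \cite[\S7.5]{Ber93} gives ring homomorphisms $H^*(Z^\an,\Z/\ell^n)\to H^*_\et(Z,\Z/\ell^n)$. In the limit we obtain a ring homomorphism
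\begin{equation}\label{eq:comparison}
H^*(Z^\an,\Q)\longrightarrow H^*_\et(Z,\Q_\ell).
\end{equation}
It is functorial in $Z$, and it is injective in degree one by the previous paragraph.

\subsection{The translation homotopy}\label{par:flow}
Let $Y=\Spec R$ be an affine $K$-scheme of finite type, and let $z=(z_1,\dots,z_n)$ be coordinates on $\bA^n$. For $f\in R[z]$ write $f(z+u)=\sum_\nu f_\nu(z)u^\nu$. Given $y\in(Y\times\bA^n)^\an$ and $t\ge0$, we define a point $y_t$ by
\[ |f(y_t)|=\max_\nu |f_\nu(y)|\,t^{|\nu|}. \]
It depends continuously on $(y,t)$, it has the same image in $Y^\an$ as $y$, and $y_0=y$. If $f=b+\sum a_jz_j$ with $b\in R$ and $a_j\in K$, then
\begin{equation}\label{eq:flow}
|f(y_t)|=\max\big\{|f(y)|,\ t\max_j|a_j|\big\}.
\end{equation}
For $t\ge\max_j|z_j(y)|$, the point $y_t$ is the Gauss point of radius $t$ in its fiber over $Y^\an$. Letting $t$ increase to $\max_j|z_j(y)|$ and then shrinking the radius to zero, we see that the preimage of any subset $N\subset Y^\an$ deformation retracts onto $N\times\{0\}$.

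The following instance of birational invariance is well known.

\begin{lem}\label{lem:remove}
Let $Y$ be a smooth quasi-projective $K$-scheme and let $Y'\subset Y$ be a smooth, closed, nowhere dense subscheme. Then $(Y\setminus Y')^\an\to Y^\an$ is a homotopy equivalence.
\end{lem}

\begin{proof}
Both spaces have the homotopy type of a complex, so we need only a weak equivalence. By \cite[Theorem~6]{McC}, it suffices to find arbitrarily small open neighborhoods $U$ of each $y\in Y'^\an$ such that $U\setminus Y'^\an\to U$ is a homotopy equivalence.

Zariski locally, there is an \'etale map $Y\to\bA^m\times\bA^n$ with $n\geq1$ such that $Y'$ is the preimage of $\bA^m\times\{0\}$. The induced map $Y'\times\bA^n\to\bA^m\times\bA^n$ is also \'etale, and the two maps induce the same extension of completed residue fields at $y$ and at $(y,0)$. By \cite[Theorem~3.4.1]{Ber93} the two analytic germs are isomorphic over $\bA^m\times\bA^n$. So we may assume $Y=Y'\times\bA^n$. The sets $U=N\times\{\max|z_j|<r\}$, with $N$ open in $Y'^\an$, give a basis of neighborhoods. The homotopy $y_t$ for $0\le t\le r/2$ preserves $U$ and $U\setminus Y'^\an$, and by \eqref{eq:flow} it moves the former into the latter.
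\end{proof}

\section{Skeletons of arrangements}\label{sec:arr}

In this section we fix non-zero linear forms $\lambda_i$, $i\in E$, on $V=\bA^r_K$ which span the dual space. We let $\Sigma$ be the complex of linearly independent subsets of $E$.

\begin{thm}\label{thm:realize}
There is a smooth projective variety $X$ over $K$ of dimension $r$ such that $X^\an$ is homotopy equivalent to $\Delta_\Sigma$.
\end{thm}

\subsection{A compactification of $V$}
Embed $V$ in $\bP^r$. The base scheme of $\lambda_i\colon\bP^r\dashrightarrow\bP^1$ is a linear subspace of the hyperplane at infinity. We blow up the strict transforms of all non-empty intersections of these subspaces, in order of increasing dimension. The result is a wonderful model $W$ in the sense of \cite{DCP}. It is smooth and projective, the complement $W\setminus V$ is a divisor with strict normal crossings, and each $\lambda_i$ extends to a morphism $W\to\bP^1$. Translations of $V$ fix the hyperplane at infinity pointwise. Hence they act on $W$ and preserve the strata of the boundary.

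Since $K$ is infinite, we can choose three distinct elements $c_{i1},c_{i2},c_{i3}\in K$ for each $i$ with the following property. If $\sum_{i\in J}b_i\lambda_i=0$ is the relation given by a minimal dependent set $J$, then $\sum_{i\in J}b_ic_{i,a(i)}\ne0$ for every map $a\colon J\to\{1,2,3\}$. Let $D_{ia}\subset\bP^{1,\an}$ be the open disk of radius $\delta$ around $c_{ia}$. We take $\delta$ less than all $|c_{ia}-c_{ia'}|$ with $a\neq a'$, and so small that always $\delta\max|b_i|<|\sum b_ic_{i,a(i)}|$. Then
\begin{equation}\label{eq:indep}
I(w):=\{i\in E\mid\lambda_i(w)\in D_{i1}\cup D_{i2}\cup D_{i3}\}\in\Sigma\qquad\text{for all }w\in W^\an .
\end{equation}

\subsection{Curves of genus two}\label{par:curves}
Put $g_i(x)=\prod_a(x-c_{ia})$. This polynomial maps $D_{ia}$ isomorphically onto the open disk of radius $\delta_{ia}=\delta|g_i'(c_{ia})|$ around $0$, and $|g_i|\ge\min_a\delta_{ia}$ outside the three disks. Choose $\varepsilon\in K^\times$ such that $\rho=|\varepsilon|^{1/2}$ is less than all $\delta_{ia}$. Let $C_i\to\bP^1$ be the double cover with affine part
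\[ C_i^\circ\colon\quad y+\varepsilon/y=g_i(x). \]
Using the coordinate $y/x^3$, one sees that it is \'etale over $\infty$.

The function $y$ identifies the preimage $R_{ia}$ of $D_{ia}$ with the annulus $\rho^2/\delta_{ia}<|y|<\delta_{ia}$. The set $O_i=\{|g_i|>\rho\}\subset\bP^{1,\an}$ is the complement of three closed disks around the $c_{ia}$, contained in the $D_{ia}$. Over $O_i$ the two solutions $y$ have absolute values $|g_i|$ and $\rho^2/|g_i|$. So the preimage of $O_i$ consists of the two sheets
\[ O_i^+=\{|y|>\rho\},\qquad O_i^-=\{|y|<\rho\}, \]
each of which maps isomorphically onto $O_i$. In particular $C_i$ is smooth, in every characteristic, and $C_i\to\bP^1$ is \'etale outside the disks $D_{ia}$.

The five open sets $O_i^+,O_i^-,R_{i1},R_{i2},R_{i3}$ cover $C_i^\an$. The only non-empty intersections of distinct members are the six annuli $O_i^\pm\cap R_{ia}$. The graph $\Theta$ has an open cover with the same intersection pattern. It consists of the two components of the complement of the midpoints of the edges, together with the three open edges.

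\subsection{The fiber product}
We define
\[ X=W\times_{(\bP^1)^E}\prod_{i\in E}C_i , \]
and we let $X^\circ\subset X$ be the preimage of $V$. The scheme $X$ is finite and flat over $W$.

\begin{lem}\label{lem:smooth}
The scheme $X$ is smooth, and $X^{\circ,\an}\to X^\an$ is a homotopy equivalence.
\end{lem}

\begin{proof}
Let $Y$ be either $W$ or a stratum of its boundary, and let $I\in\Sigma$. Some linear subspace of $V$ maps isomorphically onto $\bA^I$ under $\lambda_I=(\lambda_i)_{i\in I}$. Its action by translations identifies $Y\cap\lambda_I^{-1}(\bA^I)$ with the product of $\bA^I$ and a fiber. As $Y$ is smooth, it follows that $\lambda_I|_Y$ is smooth over $\bA^I$.

Now let $w\in Y$ be a closed point and take $I=I(w)$. Over a neighborhood of $w$, the scheme $Y\times_WX$ is \'etale over $Y\times_{(\bP^1)^I}\prod_{i\in I}C_i$, which is smooth over $\prod_{i\in I}C_i$. Hence $Y\times_WX$ is smooth. This proves the first claim. For the second, we remove the preimages of the boundary strata in order of increasing dimension and apply Lemma~\ref{lem:remove}.
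\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:realize}]
Taking products of the covers in \S\ref{par:curves}, we obtain open covers of $X^{\circ,\an}$ and of $\Delta_\Sigma$ with the same index set. We will show that all non-empty intersections are contractible and that the two nerves agree.

Consider an intersection of members of the first cover which is non-empty in every factor. It is the set $U$ of points whose image in $C_i^\an$ lies in $N_i$ for all $i$. Here $N_i$ is an annulus over one of the disks $D_{ia}$ for $i$ in some subset $I\subset E$, and $N_j=O_j^\pm$ for $j\notin I$. If $I\notin\Sigma$, then $U$ is empty by \eqref{eq:indep}.

Suppose that $I\in\Sigma$. Write $V=\bA^I\times\bA^n$, with $\lambda_I$ as the first projection and with coordinates $z$ on the second factor. Put
\[ N=\prod_{i\in I}N_i\subset\Big(\prod_{i\in I}C_i^\circ\Big)^\an,\qquad U'=N\times\bA^{n,\an}, \]
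where the products are products of analytic spaces. The space $N$ is the preimage of an open box under the tropicalization map of $\bG_m^I$. It deformation retracts onto this box \cite[\S6.3]{Ber90}. So $U'$ is contractible by \S\ref{par:flow}.

Since $O_j^\pm\cong O_j$, we can identify $U$ with the subset of $U'$ where $\lambda_j\in O_j$ for all $j\notin I$. These conditions are lower bounds on the $|\lambda_j-c_{ja}|$. If $\lambda_j$ lies in the span of the $\lambda_i$ with $i\in I$, then they hold on all of $U'$ by \eqref{eq:indep}. Otherwise $\lambda_j$ involves the coordinates $z$. By \eqref{eq:flow}, the translation homotopy in $z$ therefore preserves $U$ and $U'$, and it moves all of $U'$ into $U$ in finite time. Thus $U$ is non-empty and contractible.

The corresponding intersection in $\Delta_\Sigma$ is also empty if $I\notin\Sigma$. If $I\in\Sigma$, then moving the coordinates outside $I$ to the nearest vertex retracts it onto an open cube. By the nerve theorem \cite[Corollary~4G.3]{Hat} and Lemma~\ref{lem:smooth}, we obtain $X^\an\simeq X^{\circ,\an}\simeq\Delta_\Sigma$.

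The same argument applies over the completion of $\bar K$. The complex $\Delta_\Sigma$ is connected, as it contains the $1$-skeleton of $\Theta^E$. So the smooth projective scheme $X$ is geometrically connected, and hence is a variety.
\end{proof}

\section{Fibrations over curves}\label{sec:fib}

We now start from an arbitrary variety whose analytification maps to $\Delta_\Sigma$, and we construct algebraic maps which reflect the projections $\Delta_\Sigma\to\Theta$.

\subsection{Generic vanishing}
In characteristic zero, the next lemma is a case of the generic vanishing theorem \cite{GL,Hac}. In characteristic $p$ it is a version of a result of \cite{HP}. We include a proof, which uses Hacon's method.

\begin{lem}\label{lem:GV}
Let $Y$ be a smooth projective surface over an algebraically closed field $k$. Let $a\colon Y\to A$ be a morphism to an abelian variety with two-dimensional image. There is a dense open subset $U$ of the dual $\hat A$ such that the following holds for all $L\in U(k)$.
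\begin{enumerate}
\item If $k$ has characteristic zero, then $H^1(Y,a^*L)=0$.
\item If $k$ has characteristic $p$, then the Frobenius map $H^1(Y,a^*L)\to H^1(Y,a^*L^{p^e})$ is zero for $e\gg0$.
\end{enumerate}
\end{lem}

\begin{proof}
After composing $a$ with an isogeny, we may assume that $A$ is principally polarized. Let $\mathcal P$ be the pull-back of the Poincar\'e bundle to $Y\times\hat A$, let $\pi$ be the projection to $\hat A$, and put $\mathcal H=R^1\pi_*\mathcal P$. Let $M$ be a power of a principal polarization of $\hat A$, with exponent invertible in $k$. We take the exponent so large that $\mathcal H\otimes M$ is globally generated and $H^2(\hat A,\pi_*\mathcal P\otimes M)=0$. By the Leray spectral sequence, the map
\begin{equation}\label{eq:leray}
H^1(Y\times\hat A,\mathcal P\otimes\pi^*M)\longrightarrow H^0(\hat A,\mathcal H\otimes M)
\end{equation}
is then surjective. Its source is $H^1(Y,a^*\mathcal E)$, where the vector bundle $\mathcal E$ on $A$ is the Fourier--Mukai transform of $M$.

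The isogeny $\phi_M\colon\hat A\to A$ has degree invertible in $k$, and $\phi_M^*\mathcal E$ is a direct sum of copies of $M^{-1}$ \cite[Proposition~3.11]{Muk}. Let $Y'=Y\times_A\hat A$, with projection $b\colon Y'\to\hat A$. Pull-back along the \'etale covering $Y'\to Y$ is injective on the cohomology of vector bundles, and $b$ is generically finite onto its image on each component of $Y'$.

In characteristic zero we have $H^1(Y',b^*M^{-1})=0$ by Mumford's vanishing theorem \cite{Mum}. So the source of \eqref{eq:leray} vanishes, and $\mathcal H=0$. Generic base change gives (1).

In characteristic $p$ we use that $R^1b_*\omega_{Y'}=0$, which holds for surfaces in every characteristic \cite[Theorem~10.4]{Kol13}. By Serre duality and Serre vanishing, $H^1(Y',b^*M^{-p^e})=0$ for $e\gg0$. Fix such an $e$, and let $g\colon Y_e\to Y$ be the $e$-th power of the absolute Frobenius, with the $k$-structure on the source which makes it $k$-linear. Then
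\[ H^1\big(Y_e\times\hat A,(g\times1)^*\mathcal P\otimes\pi^*M\big)=H^1(Y_e,g^*a^*\mathcal E)=0. \]
Put $\mathcal H_e=R^1\pi_*(g\times1)^*\mathcal P$. Since \eqref{eq:leray} is surjective, the map $\mathcal H\otimes M\to\mathcal H_e\otimes M$ kills all global sections. Hence it is zero. Now (2) holds on the dense open set where the formation of $\mathcal H$ commutes with base change.
\end{proof}

\subsection{The fibration attached to a map to $\Theta$}
In the rest of this section, $X$ is a smooth projective variety over $K$, and $Z=X_{\bar K}$.

\begin{thm}\label{thm:fibration}
Let $X^\an\to\Theta$ be a continuous map which is injective on rational cohomology, and let $\psi\colon Z^\an\to\Theta$ be the induced map. There is a surjective morphism $f\colon Z\to C$ onto a smooth projective curve over $\bar K$ such that
\begin{enumerate}
\item the subfield $\bar K(C)\subset\bar K(Z)$ is stable under $\Aut(\bar K/K)$, and
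\item $\psi^*H^1(\Theta,\Q)\subset f^*H^1(C^\an,\Q)$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $H$ be the image of $\pi_1(Z^\an)$ in the free group $\pi_1(\Theta)$. By Lemma~\ref{lem:transfer}, the restriction $H^1(\Theta,\Q)\to\Hom(H,\Q)$ is injective. So $H$ is free of finite rank at least two. By \S\ref{par:etale}, the group $\pi_1^\et(Z)$ surjects onto the profinite completion $\hat H$.

Every character $\chi\colon\pi_1(\Theta)\to\mu_{\ell^\infty}(\bar K)$ gives a character of $\pi_1^\et(Z)$, and hence a torsion line bundle $L_\chi$ on $Z$. It is trivial if and only if $\chi|_H$ is trivial. The $L_\chi$ form a non-zero divisible subgroup $\Lambda\subset\Pic(Z)$. As the N\'eron--Severi group is finitely generated, $\Lambda$ lies in $\Pic^0(Z)$. Its reduced Zariski closure $P$ is an abelian variety of positive dimension. The Poincar\'e bundle gives a morphism $a\colon Z\to\hat P$, unique up to translation, which induces the inclusion $P\to\Pic^0(Z)$. Let $f\colon Z\to C$ be the first map in its Stein factorization. Then $C$ is normal of positive dimension.

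The covering of $\Theta$ with group $H_1(\Theta,\Z/\ell^n)$ pulls back to a covering of $X^\an$, so it defines a finite \'etale covering of $X$. Over $\bar K$, the direct image of its structure sheaf is the sum of the $L_\chi$ with $\chi^{\ell^n}=1$. Therefore $\Lambda$ and $P$ are stable under $\Aut(\bar K/K)$. This proves (1).

Next we show that $C$ is a curve. Suppose that $\dim C\ge2$. Let $Y\subset Z$ be a general smooth complete intersection surface. Then $a(Y)$ has dimension two, and $\pi_1^\et(Y)$ surjects onto $\pi_1^\et(Z)$ and hence onto $\hat H$. Let $\kappa$ be a finite field or $\bar\Q_\ell$, and suppose that we have embedded the image of $\chi$ in $\kappa^\times$. Since $\hat H$ is free of rank at least two, $H^1(\hat H,\kappa_\chi)\neq0$. By inflation,
\begin{equation}\label{eq:jump}
H^1_\et(Y,\kappa_\chi)\ne0 .
\end{equation}
Let $U\subset P$ be the open set given by Lemma~\ref{lem:GV}. As $\Lambda$ is dense in $P$, we can choose $\chi$ such that $L_\chi$ is non-trivial and $L_\chi^{\pm1}\in U$. Put $L=L_\chi|_Y$; it is again non-trivial.

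In characteristic zero take $\kappa=\bar\Q_\ell$. By the Lefschetz principle and Hodge theory, the space \eqref{eq:jump} has dimension $h^1(L)+h^1(L^{-1})=0$, a contradiction. In characteristic $p$ take a finite field $\kappa=\F_q\subset\bar K$ containing the values of $\chi$. The $q$-th power map followed by the isomorphism $L^q\cong L$ is an endomorphism $F_q$ of $L$, and we have the Artin--Schreier sequence
\[ 0\longrightarrow\kappa_\chi\longrightarrow L\xrightarrow{\ F_q-1\ }L\longrightarrow0 \]
on the \'etale site of $Y$. Since $H^0(Y,L)=0$, it follows from \eqref{eq:jump} that $F_q$ has a non-zero fixed vector in $H^1(Y,L)$. But $F_q$ is nilpotent there by Lemma~\ref{lem:GV}. So $C$ is a curve in both cases.

It remains to prove (2). Let $\alpha\in H^1(\Theta,\Z)$ and $c\in C^\an$. The fiber of $Z^\an\to C^\an$ over $c$ is the analytification of a geometrically connected projective scheme over $\mathscr H(c)$. Let $Z_c$ be its base change to an algebraic closure. Each $L_\chi$ is pulled back from $C$, so it is trivial on $Z_c$. By Kummer theory, the cyclic covering defined by $\chi$ splits over $Z_c$. Applying this to the reductions of $\alpha$ modulo $\ell^n$, we find that the image of $\alpha$ in $H^1(Z_c^\an,\Z)$ is divisible by every power of $\ell$. This group is free of finite rank, so the image is zero. By Lemma~\ref{lem:transfer}, the rational class $\psi^*\alpha$ vanishes on every fiber of $Z^\an\to C^\an$. This is a map of compact Hausdorff spaces with connected fibers, so the Leray spectral sequence shows that $\psi^*\alpha$ comes from $H^1(C^\an,\Q)$.
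\end{proof}

\subsection{The matroid of a skeleton}
Let $\Sigma$ be any simplicial complex with finite vertex set $E$.

\begin{prop}\label{prop:algebraic}
Suppose that there is a continuous map $X^\an\to\Delta_\Sigma$ which is injective on rational cohomology. Then there are subfields $F_i\subset\bar K(Z)$, $i\in E$, of transcendence degree one over $\bar K$ and stable under $\Aut(\bar K/K)$, such that $(F_i)_{i\in I}$ is algebraically independent over $\bar K$ if and only if $I\in\Sigma$.
\end{prop}

\begin{proof}
Fix a non-zero $\alpha\in H^1(\Theta,\Q)$, and let $\alpha_i\in H^1(Z^\an,\Q)$ be its pull-back under the $i$-th projection. If $I\in\Sigma$, then the projection $\Delta_\Sigma\to\Theta^I$ has a section. If $I\notin\Sigma$, then its image has dimension less than $|I|$. By the hypothesis and Lemma~\ref{lem:transfer}, the product $\alpha_I=\prod_{i\in I}\alpha_i$ is therefore non-zero if and only if $I\in\Sigma$.

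Each projection $\Delta_\Sigma\to\Theta$ has a section, so Theorem~\ref{thm:fibration} gives maps $f_i\colon Z\to C_i$ and classes $\beta_i\in H^1(C_i^\an,\Q)$ with $\alpha_i=f_i^*\beta_i$. Put $F_i=\bar K(C_i)$. We have to show that $f_I\colon Z\to\prod_{i\in I}C_i$ is surjective if and only if $\alpha_I\ne0$.

The class $\alpha_I$ is pulled back from $f_I(Z)^\an$. So it vanishes if $\dim f_I(Z)<|I|$, by \S\ref{par:finite}. Conversely, suppose that $f_I$ is surjective. The images of the $\beta_i$ under \eqref{eq:comparison} are non-zero, so their exterior product is non-zero in $H^*_\et(\prod_{i\in I}C_i,\Q_\ell)$. A surjective morphism of smooth projective varieties is injective on $\ell$-adic cohomology \cite[Proposition~1.2.4]{Kle}. Thus $\alpha_I$ has non-zero image in $H^*_\et(Z,\Q_\ell)$.
\end{proof}

\begin{thm}\label{thm:matroids}
If $\Sigma$ is the independence complex of a matroid which is linear over $K$, then $\Delta_\Sigma$ is skeletal over $K$. If $\Delta_\Sigma$ is skeletal over $K$, then $\Sigma$ is the independence complex of a matroid which is algebraic over $\bar K$. In particular, if $K$ is algebraically closed of characteristic zero, then $\Delta_\Sigma$ is skeletal over $K$ if and only if $\Sigma$ is the independence complex of a matroid which is linear over $\C$.
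\end{thm}

\begin{proof}
The first two statements are Theorem~\ref{thm:realize} and Proposition~\ref{prop:algebraic}. In characteristic zero, taking differentials shows that an algebraic matroid is linear over an extension field. By the Nullstellensatz it is then linear over every algebraically closed field of characteristic zero.
\end{proof}

\section{Equations and algebraic matroids}\label{sec:eq}

We now encode equations by simplicial complexes. The complex must not depend on the solution or on the field, so we have to rule out accidental coincidences.

\subsection{Elementary systems}

\begin{defn}
An \emph{elementary system} is a finite set $B\supsetneq\{0,1\}$ together with a list of formal relations $a+b=c$ and $ab=c$. We require that $a,b,c\in B\setminus\{0\}$, that $c\notin\{a,b\}$, and that $a,b\ne1$ in the multiplicative relations. A \emph{solution} in a division ring $D$ is a map $s\colon B\to D$ with $s(0)=0$ and $s(1)=1$ which satisfies the relations.
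\end{defn}

\begin{lem}\label{lem:system}
Let $S$ be an affine scheme of finite type over $\Z$. There is an elementary system with the following properties.
\begin{enumerate}
\item If $L$ is an infinite field and $S(L)\ne\emptyset$, then there is an injective solution in $L$.
\item The values of any solution in a division ring generate a commutative subfield $L$, and $S(L)\ne\emptyset$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S\subset\bA^n_\Z$, $n\geq1$, be defined by polynomials $f_j$. We introduce three $n$-tuples of variables $z,t,t'$ and write
\[ f_j(z-t-t')=\sum_{\mu=1}^Nm_{j\mu}-\sum_{\mu=1}^Nm'_{j\mu}, \]
where $N\ge1$ and each $m_{j\mu}$ and $m'_{j\mu}$ is zero or a monomial with coefficient $1$. With further variables $w_{j0},\dots,w_{jN}$, we form the sums
\[ w_{j0}+m_{j1}+w_{j1}+\dots+m_{jN}+w_{jN},\qquad
   w_{jN}+m'_{j1}+w_{j,N-1}+\dots+m'_{jN}+w_{j0}, \]
omitting the zero terms. Let $d\ge2$ bound the degrees of these monomials. The set $B$ consists of $0$, the monomials of degree at most $d$ in $z,t,t',w$, and one symbol for each initial partial sum with at least two terms. For each $j$, the two total sums receive the same symbol. We impose the relation $ab=c$ for each ordered pair of non-constant monomials whose product $c$ has degree at most $d$. We also impose the additive relations which build the partial sums one term at a time.

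In any solution the values of the variables commute, and the equality of the total sums says that $f_j(z-t-t')=0$. This proves (2).

Given $\xi\in S(L)$, the substitution $z=\xi+t+t'$ satisfies all relations in the ring $L[t,t',w]$. The variables become pairwise non-associate irreducible polynomials, so the monomials have distinct non-zero values. A partial sum with at least two terms has the form $w+g$, where the variable $w$ is its first term and $g\ne0$ does not involve $w$. So it is neither zero nor the value of a monomial. If two different partial sums involve the same variables $w_{j\mu}$, then either they are the two total sums, or they are consecutive and differ by a monomial. Thus the elements of $B$ have distinct values. Specializing $t,t',w$ to general elements of $L$ gives (1).
\end{proof}

\subsection{The complex of an elementary system}\label{par:gadgets}
A \emph{quadrangle} is a labeling $(q_{jk})$ of the six pairs in $\{0,1,2,3\}$ by elements of $B\cup\{\infty\}$. To an elementary system we attach quadrangles of types $\mathrm I_a$ and $\mathrm{II}_a$ for each $a\in B\setminus\{0,1\}$, and one quadrangle for each relation:
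\[
\begin{array}{c|cccccc|ccc}
 & q_{01}&q_{02}&q_{03}&q_{12}&q_{13}&q_{23}& u_1&u_2&u_3\\ \hline
\mathrm I_a & 0&1&a&\infty&\infty&\infty & (1,0)&(1,1)&(1,a)\\
\mathrm{II}_a & \infty&1&a&0&0&0 & (0,1)&(1,1)&(a^{-1},1)\\
a+b=c & 0&a&\infty&\infty&b&c & (1,0)&(1,a)&(0,-b)\\
ab=c & 1&0&b&a&\infty&c & (1,1)&(1-a^{-1},0)&(1,b)
\end{array}
\]
The last three columns explain the labels. Over a division ring, let the \emph{slope} of a non-zero vector $(u,v)$ be $u^{-1}v$, or $\infty$ if $u=0$. With $u_0=(0,0)$, the vector $u_j-u_k$ has slope $q_{jk}$ when $a,b,c$ are replaced by their values in an injective solution. In each quadrangle, each of the triangles $012$, $013$ and $023$ has three distinct labels.

Let $E$ consist of $B\cup\{\infty\}$ and of four new elements $p_0,\dots,p_3$ for each quadrangle. We call the following subsets \emph{lines}: the set $B\cup\{\infty\}$; the sets $\{p_j,p_k,q_{jk}\}$ in each quadrangle; and the sets $\{p_1,p_2,p_3,q_{12}\}$ in the quadrangles of types $\mathrm I$ and $\mathrm{II}$. The \emph{complex of the system} is the simplicial complex $\Sigma$ whose faces are the subsets of $E$ with at most two elements and the triples not contained in a line.

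\begin{lem}\label{lem:linear}
If the system has an injective solution in an infinite field $L$, then $\Sigma$ is the independence complex of a spanning family of vectors in $L^3$.
\end{lem}

\begin{proof}
Adjoin to $L^2$ one basis vector $e_\gamma$ for each quadrangle $\gamma$. Represent $a\in B$ by $(1,s(a))$, the element $\infty$ by $(0,1)$, and the element $p_j$ of $\gamma$ by $e_\gamma+u_j$. No two of these vectors are proportional. So a dependent triple which is not contained in $L^2$ has at least two elements from one quadrangle and none from any other. By the table, the dependent triples are exactly those contained in a line. Now take a general linear projection to $L^3$.
\end{proof}

\subsection{One-dimensional groups}\label{par:groups}
Let $k\subset\Omega$ be algebraically closed fields. A \emph{point} is an algebraically closed intermediate field of transcendence degree one over $k$. Independence of points means algebraic independence over $k$.

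Let $G$ be a smooth connected one-dimensional algebraic group over $k$, written additively. Its endomorphism ring has a division ring of fractions $D_G$; see \cite[\S2.2]{BCD}. If $G$ is $\bG_m$ or an elliptic curve, then $D_G$ is $\Q$, a quadratic field, or a quaternion algebra over $\Q$. If $G=\bG_a$, then $D_G=k$ in characteristic zero. In characteristic $p$ it is the ring of fractions $k(F)$ of the skew polynomial ring with $Fc=c^pF$.

Every non-zero endomorphism acts bijectively on $V_G=G(\Omega)/G(k)$, so $V_G$ is a left vector space over $D_G$. A non-zero $x\in V_G$ determines a point $[x]$, the algebraic closure of its field of definition. This point depends only on $D_Gx$. If $[x]\neq[y]$, then two non-zero vectors in $D_Gx\oplus D_Gy$ determine the same point only if they are proportional. An isogeny $G\to G'$ induces an isomorphism $V_G\to V_{G'}$ which preserves points. A composition of such isomorphisms and their inverses will be called a \emph{quasi-isogeny}. The quasi-isogenies of $V_G$ to itself are the elements of $D_G^\times$.

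We use the following form of the group configuration theorem.

\begin{thm}[{Evans--Hrushovski \cite[\S2.1]{EH}}]\label{thm:EH}
Let $p_0,p_1,p_2,q_{01},q_{02},q_{12}$ be six distinct points whose dependent triples are exactly $\{q_{01},q_{02},q_{12}\}$ and the three triples $\{p_j,p_k,q_{jk}\}$. Then there are a group $G$ as above and $z_0,z_1,z_2\in V_G$ such that $p_j=[z_j]$ and $q_{jk}=[z_j-z_k]$.
\end{thm}

The next lemma is a standard stabilizer argument; compare \cite{EH,Zie}.

\begin{lem}\label{lem:rigid}
Let $x,y\in V_G$ and $x',y'\in V_{G'}$ be non-zero. Suppose that $[x]=[x']\ne[y]=[y']$ and $[x+y]=[x'+y']$. Then some quasi-isogeny sends $x$ to $x'$ and $y$ to $y'$.
\end{lem}

\begin{proof}
Choose representatives, and let $A_1,A_2\subset G\times G'$ be the closed irreducible curves over $k$ with generic points $(x,x')$ and $(y,y')$. These generic points are independent, and their sum has transcendence degree one. So the closure of $A_1+A_2$ is an irreducible curve, and it equals $A_1+b$ for every $b\in A_2(k)$. Hence the stabilizer of $A_1$ contains $A_2-A_2$, and both curves are cosets of its reduced identity component $N$. Changing the representatives, we may assume that $(x,x')$ and $(y,y')$ lie in $N(\Omega)$. The projections $G\leftarrow N\to G'$ are isogenies, and they give the required map.
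\end{proof}

\subsection{From points to solutions}
We fix an elementary system with complex $\Sigma$. Suppose that to each element of $E$ we have assigned a point, such that the independent subsets are exactly the faces of $\Sigma$. We denote an element and its point by the same symbol.

\begin{prop}\label{prop:solution}
There are a group $G$, vectors $x,y\in V_G$ and a solution $s\colon B\to D_G$ such that $\infty=[y]$ and $a=[x+s(a)y]$ for all $a\in B$.
\end{prop}

\begin{proof}
We first claim that for each quadrangle there are a group $G'$ and vectors $z_0,\dots,z_3\in V_{G'}$ with $q_{jk}=[z_j-z_k]$ for all six pairs. Theorem~\ref{thm:EH} applies to each of the triangles $012$, $013$ and $023$. The first gives $G'$ and $z_0,z_1,z_2$. The second gives vectors $z_0',z_1',z_3'$ for some other group. By Lemma~\ref{lem:rigid}, applied to $(z_0,-z_1)$ and $(z_0',-z_1')$, we may assume that this group is $G'$ and that $z'_0=z_0$ and $z_1'=z_1$. Put $z_3=z_3'$. In the same way, the third triangle gives vectors $z_0,z_2,z_3''$. Applying the lemma to $(z_0,-z_3)$ and $(z_0,-z_3'')$, we get a scalar which fixes $z_0$ and sends $z_3$ to $z_3''$. So $z_3''=z_3$, and the claim follows.

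A quadrangle of type $\mathrm I$ now provides $G$ and $x,y\in V_G$ with $0=[x]$, $\infty=[y]$ and $1=[x+y]$. Put $\Pi=D_Gx\oplus D_Gy$, and call a point \emph{linear} if it is determined by a vector of $\Pi$. Any three distinct linear points have the form $[u],[u'],[u+u']$ with $u,u'\in\Pi$. So Lemma~\ref{lem:rigid} has two consequences for a quadrangle. If the labels of the triangle $012$ are linear, then we may assume that $G'=G$ and that $z_1-z_0$ and $z_2-z_0$ lie in $\Pi$. If the labels of $013$ are linear as well, then $z_3-z_0$ also lies in $\Pi$.

Let $a\in B\setminus\{0,1\}$. The first consequence applies to $\mathrm I_a$ and to $\mathrm{II}_a$. Write $z_3-z_0=(z_1-z_0)+(z_3-z_1)$ in each of them and rescale. We obtain
\[ a=[x+y']=[x'+y]\qquad\text{with } [y']=[y]\text{ and }[x']=[x]. \]
By Lemma~\ref{lem:rigid} we have $y'\in D_Gy$. So all points of $B$ are linear, and we can define an injective map $s$ by $a=[x+s(a)y]$.

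Finally, consider the quadrangle of a relation. We may now assume that the vectors $z_j-z_0$ lie in $\Pi=D_G^2$. Their differences have the slopes given by the values of the labels. After rescaling, $z_1-z_0$ is the vector $u_1$ of the table. The triangles $012$ and $013$ then force $z_2-z_0=u_2$ and $z_3-z_0=u_3$, with $s(a),s(b)$ in place of $a,b$. The slope of $u_2-u_3$ is $s(a)+s(b)$ or $s(a)s(b)$ respectively, and it equals $s(c)$.
\end{proof}

\subsection{Descent}
Now let $X$ be a variety over $K$, let $k=\bar K$, and let $\Omega$ be an algebraic closure of $\bar K(X)$. The group $\mathfrak G=\Aut(\Omega/K(X))$ surjects onto $\Aut(\bar K/K)$, because $X$ is geometrically integral.

\begin{prop}\label{prop:descent}
In the situation of Proposition~\ref{prop:solution}, suppose that all the given points are stable under $\mathfrak G$, that $G=\bG_a$, and that the values of $s$ generate a commutative subfield $L\subset D_G$. Then $L$ is isomorphic to a subfield of $K$.
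\end{prop}

\begin{proof}
The group $\mathfrak G$ acts on $D_G$ through the coefficients, and it acts semilinearly on $V_G=\Omega/k$. For $\sigma\in\mathfrak G$, Lemma~\ref{lem:rigid} gives $c_\sigma\in D_G^\times$ with $\sigma x=c_\sigma x$ and $\sigma y=c_\sigma y$. For $a\in B$, the vector $\sigma(x+s(a)y)=c_\sigma x+\sigma(s(a))c_\sigma y$ is proportional to $x+s(a)y$. It follows that
\begin{equation}\label{eq:conj}
\sigma(b)=c_\sigma b\,c_\sigma^{-1}\qquad\text{for all }b\in L .
\end{equation}
In characteristic zero $D_G=\bar K$ is commutative, and we get $L\subset K$.

In characteristic $p$, let $\ord$ be the $F$-adic valuation on $D_G=k(F)$. It is invariant under $\mathfrak G$ and has residue field $k$. Conjugation by an element of order $n$ induces the map $c\mapsto c^{p^n}$ on $k$. Since $c_{\sigma\tau}=\sigma(c_\tau)c_\sigma$, the map $\sigma\mapsto\ord(c_\sigma)$ is a homomorphism to $\Z$. It has finite image because $x$ has a finite orbit, so it is zero. By \eqref{eq:conj}, the residue field $\kappa$ of $(L,\ord)$ is fixed by $\mathfrak G$. Thus $\kappa$ lies in the perfect closure of $K$.

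If $\ord$ is trivial on $L$, then $L\cong\kappa$. This field is finitely generated, so a power of Frobenius maps it into $K$. Otherwise $L$ contains an element of order $n>0$. As $L$ is commutative, we get $\kappa\subset\F_{p^n}$. A finite subfield of the perfect closure of $K$ is contained in $K$. The completion of $L$ is isomorphic to $\kappa((t))$, and this embeds in $K$ by sending $t$ to any element with $0<|t|<1$.
\end{proof}

\section{Universality}\label{sec:univ}

\subsection{An auxiliary curve}
We still have to exclude the multiplicative group and elliptic curves in Proposition~\ref{prop:solution}, without imposing any condition on $K$.

\begin{lem}\label{lem:curve}
There is an affine scheme $T$ of finite type over $\Z$ which has a point over every non-Archimedean field, and has no point over any number field of degree at most two.
\end{lem}

\begin{proof}
The curve $y+y^7+x^7=0$ has a smooth closure in $\bP^2_\Q$. Its gonality over $\bar\Q$ is six, so it is neither hyperelliptic nor bielliptic. By a theorem of Harris and Silverman \cite{HS}, which rests on Faltings' theorem, such a curve has only finitely many points of degree at most two over $\Q$. Let $h\in\Z[x]$ be a primitive polynomial vanishing at their $x$-coordinates. Let $T$ be the open subscheme $h\neq0$ of the affine curve over $\Z$. For every $x\in K$ with $|x|<1$, Hensel's lemma gives a solution $y\in K$. There are infinitely many such $x$, and only finitely many are roots of $h$.
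\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $S$ be a scheme of finite type over $\Z$. There is a finite complex $\Delta$ of dimension three such that, for every complete non-trivially valued non-Archimedean field $K$, the following are equivalent:
\begin{enumerate}
\item $S(K)\neq\emptyset$.
\item $\Delta$ is homotopy equivalent to $X^\an$ for a smooth projective threefold $X$ over $K$.
\item $\Delta$ is skeletal over $K$.
\item There are a smooth projective variety $X$ over $K$ and a continuous map $X^\an\to\Delta$ which is injective on rational cohomology.
\end{enumerate}
\end{thm}

\begin{proof}
Replacing $S$ by the disjoint union of the members of a finite affine cover, we may assume that $S$ is affine. Apply Lemma~\ref{lem:system} to $S\times T$, with $T$ as in Lemma~\ref{lem:curve}. Let $\Sigma$ be the complex of the resulting system, and put $\Delta=\Delta_\Sigma$. The largest faces of $\Sigma$ have three elements, so $\dim\Delta=3$.

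If (1) holds, then $S\times T$ has a $K$-point, and the system has an injective solution in $K$. Lemma~\ref{lem:linear} and Theorem~\ref{thm:realize} give (2). The implications $(2)\Rightarrow(3)\Rightarrow(4)$ are clear.

Assume (4). Let $\Omega$ be an algebraic closure of $\bar K(X)$. The algebraic closures in $\Omega$ of the fields $F_i$ of Proposition~\ref{prop:algebraic} are points. They are stable under $\Aut(\Omega/K(X))$, and their independent subsets are the faces of $\Sigma$. Proposition~\ref{prop:solution} gives a group $G$ and a solution in $D_G$. By Lemma~\ref{lem:system}, its values generate a commutative field $L$ over which both $S$ and $T$ have a point. If $G$ were $\bG_m$ or an elliptic curve, then $L$ would be a number field of degree at most two, by \S\ref{par:groups}. This contradicts Lemma~\ref{lem:curve}. So $G=\bG_a$, and $L$ embeds in $K$ by Proposition~\ref{prop:descent}. Hence $S(K)\ne\emptyset$.
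\end{proof}

\subsection{Dependence on the ground field}

\begin{cor}\label{cor:char}
Let $\mathscr P$ be a finite set of primes. There is a finite complex which is skeletal over $K$ if and only if the characteristic of $K$ lies in $\mathscr P$. There is another which is skeletal over $K$ if and only if the characteristic of $K$ does not lie in $\mathscr P$.
\end{cor}

\begin{proof}
Let $n$ be the product of the primes in $\mathscr P$, and take $S=\Spec\Z/n$ and $S=\Spec\Z[1/n]$.
\end{proof}

\begin{cor}\label{cor:local}
Let $K$ and $K'$ be non-Archimedean local fields. If the same three-dimensional finite complexes are skeletal over $K$ and over $K'$, then $K\cong K'$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main}, the fields have the same characteristic, and a polynomial over $\Z$ has a root in $K$ if and only if it has one in $K'$. In positive characteristic they therefore contain the same finite fields, so they are isomorphic.

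Let $K$ and $K'$ be finite extensions of $\Q_p$ and $\Q_{p'}$. Suppose that $p\ne p'$. Choose a prime $n\ne p$ greater than $[K':\Q_{p'}]$, and an integer $d$ with $d\equiv1\bmod p$ and $d\equiv p'\bmod p'^2$. Then $x^n-d$ has a root in $K$ by Hensel's lemma and none in $K'$ by Eisenstein's criterion. So $p=p'$. By Krasner's lemma, $K$ is generated over $\Q_p$ by a root of a polynomial over $\Z$ which is irreducible over $\Q_p$. Hence $K$ embeds in $K'$ over $\Q_p$. By symmetry, the two fields are isomorphic.
\end{proof}

\begin{rem}
Once the polynomial $h$ of Lemma~\ref{lem:curve} is fixed, the complex $\Delta$ can be computed from equations for $S$. A projective $\Q$-scheme has a point over $\Q((t))$ if and only if it has a rational point. So deciding which $\Delta_\Sigma$ are skeletal over $\Q((t))$ is at least as hard as deciding which projective $\Q$-schemes have a rational point.
\end{rem}

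\begin{rem}
The obstructions above apply to the dual complexes of strictly semistable models of smooth projective varieties, by \cite{Ber99}. They also apply to tropical skeletons. Let $U$ be a sch\"on subvariety of a torus, in the setting of \cite[\S9]{GRW}. Its tropical skeleton is a deformation retract of $U^\an$. A suitable refinement of a tropical fan gives a smooth projective compactification of $U$ whose boundary has strict normal crossings. By Lemma~\ref{lem:remove}, the tropical skeleton is therefore skeletal. Thus some skeletons over $\C_p$ are not homotopy equivalent to the tropical skeleton of any such variety in characteristic $p$, and conversely.
\end{rem}

\begin{rem}
For algebraically closed $K$, condition (1) of Theorem~\ref{thm:main} depends only on the characteristic. So our complexes do not distinguish $\C_p$ from $\C_{p'}$. We have not proved a version of the theorem in which $S$ is cut out by valuative inequalities as well as by equations.
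\end{rem}

\appendix
\section{Summary of notations}

\begin{center}\small
\begin{tabular}{rll}
$\Theta$ & The graph with two vertices and three edges. & \S1\\
$\Delta_\Sigma$ & The subcomplex of $\Theta^E$ defined by $\Sigma$. & \eqref{eq:Delta}\\
$\ell$ & A prime invertible in the residue field of $K$. & \S\ref{par:etale}\\
$y_t$ & The translation homotopy. & \S\ref{par:flow}\\
$R_{ia},\,O_i^\pm$ & The open sets covering $C_i^\an$. & \S\ref{par:curves}\\
$p_j,\,q_{jk}$ & The elements and labels of a quadrangle. & \S\ref{par:gadgets}\\
$D_G$ & The division ring of fractions of $\operatorname{End}(G)$. & \S\ref{par:groups}\\
$V_G$ & The $D_G$-vector space $G(\Omega)/G(k)$. & \S\ref{par:groups}\\
$[x]$ & The point determined by $x\in V_G$. & \S\ref{par:groups}
\end{tabular}
\end{center}

\end{document}
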